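# Optimal evaluation of read-once formulas is PSPACE-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** The variables of a read-once AND/OR formula are independent random bits with known probabilities. We must evaluate the formula by testing variables adaptively, at minimum expected cost. This problem has been studied since the 1970s. It is solvable in polynomial time at depth two, but its NP-hardness has been open. We prove that it is PSPACE-complete, already for depth three, unit costs, and probabilities with polynomially bounded denominators. Finding an optimal first test is also PSPACE-hard. The proof uses interchange arguments to show that an optimal strategy is essentially greedy except at prescribed ties. The choices made at those ties encode a game against nature.

## 1. Introduction

A *read-once formula* $F$ is a rooted tree of AND and OR gates with $n$ distinct variables at its leaves. Its *depth* is the largest number of gates on a root-to-leaf path. Each variable has a rational testing cost and equals 1 with a given rational probability, independently of the others.

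A *strategy* tests variables one at a time, adaptively, until the observed values logically determine $F$. Let OPT be the minimum expected cost of a strategy. The problem is known as stochastic Boolean function evaluation for read-once formulas, as probabilistic AND-OR tree resolution, and as sequential testing of series-parallel systems.

### Previous results

Optimal strategies can be computed in polynomial time in the following cases:

- depth at most two (Boros and Ünlüyurt [2]; Greiner, Hayward, Jankowska and Molloy [6]);
- depth three with identical costs and probabilities [2];
- balanced trees with identical costs and probabilities (Tarsi [13]);
- a bounded number of gates that have leaf children [6].

The complexity of the general problem is stated as open in [4, 6, 8], and in [7] for unit costs as well. In January 2026, Hellerstein, Plank and Schewior [9] called it "a problem studied since the 1970s whose NP-hardness is still open."

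To my knowledge, hardness was known only outside the read-once class. The problem is NP-hard for monotone DNF formulas [1] and for $s$–$t$ connectivity in general graphs (see [9]). For arbitrary formulas, Zong, Lehtonen and Rintanen [15] recently proved #P-hardness and membership in PSPACE.

### New result

**Theorem 1.**

**(a)** Deciding whether $\mathrm{OPT}\le t$, given a read-once instance and a rational $t$, is PSPACE-complete.

**(b)** For some constant $c$, it is PSPACE-hard to distinguish $\mathrm{OPT}\le t-n^{-c}$ from $\mathrm{OPT}\ge t+n^{-c}$. This holds when all costs are 1, all probabilities lie in $(0,1)$ and have denominators at most $n^c$, and
$$F=\bigvee_g\Big(w_g\wedge\bigvee_{y\in Y_g}y\Big).\tag{1}$$
In particular, there is no FPTAS for OPT unless P = PSPACE.

**(c)** Finding the first test of an optimal strategy is PSPACE-hard under polynomial-time Turing reductions, even for unit costs and depth at most three.

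Depth three is best possible unless P = PSPACE. Part (c) addresses the usual formulation of the problem, in which an algorithm only has to name the next test. The theorem also closes the gap left in [15] for arbitrary formulas.

### Method

Our use of interchange arguments parallels the solution of the Unanimous Vote problem by Duman Keles, Hellerstein, Marwaha, Musco and Yang [5]. They follow the outcomes on which evaluation has not yet ended and compute the exact effect of interchanging two tests. They deduce that some optimal order is greedy at all but one position. At their "unbiased" positions an interchange is free, and those ties turn out to be harmless.

We build formulas in which ties matter. Consider $w\wedge(y_1\vee\dots\vee y_L)$, where the $y_i$ are almost surely 0 and $\Pr[w=0]=1/L$. Testing all the $y_i$ costs $L$. Testing $w$ first also costs $1+(1-1/L)L=L$. Each such term therefore offers one free binary choice. An interchange inequality fixes when these choices are made and what is known at the time. The rare events $y_i=1$ make the choices interact.

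Our interchange inequality is a form of Smith's ratio rule [12]. We charge the cost of $w$ to later tests, in the spirit of [10, 14]. Rare events and stochastic satisfiability were combined in [11] to prove hardness of online matching. The only external theorem we use is Theorem 2.

## 2. A PSPACE-hard selection game

A *stochastic 3-CNF* $\varphi$ has ordered variables. Each is set either by a fair coin or by a player who sees all earlier values. Let $\mathrm{val}(\varphi)$ be the maximum expected number of satisfied clauses.

**Theorem 2** (Condon, Feigenbaum, Lund and Shor [3, Theorem 3.1 and its proof]; see also [11]). There is a constant $\alpha>0$ such that, for stochastic 3-CNFs with $m$ clauses, it is PSPACE-hard under polynomial-time many-one reductions to distinguish $\mathrm{val}(\varphi)=m$ from $\mathrm{val}(\varphi)\le(1-\alpha)m$.

By repeating every clause a constant number of times, we may assume that $m$ is even and that $\mathrm{val}(\varphi)\le m-2$ in the second case.

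A *selection game* consists of a graph $([N],E)$, positive integer weights $\lambda_v$ with sum $\Lambda$, and a set $R\subseteq[N]$ of *risky* vertices. The bits $\xi_v$ for $v\in R$ are independent and fair. For $v\notin R$ put $\xi_v=1$.

A *policy* is a vector $d\in\{0,1\}^N$ in which each $d_v$ is a function of $\xi_1,\dots,\xi_v$. It *picks* $v$ if $d_v=1$. It is *legal* if always $d_v\le\xi_v$ for all $v$ and $d_ud_v=0$ for all $uv\in E$. Let $\mathrm{val}$ be the maximum of $\mathbb E\sum_v\lambda_vd_v$ over legal policies.

**Lemma 3.** Consider games with $\Lambda\le N^{O(1)}$ in which vertex 1 is not risky and is adjacent to every other vertex. Let $\mathrm{val}^-$ be the value with vertex 1 deleted, so that $\mathrm{val}=\max(\lambda_1,\mathrm{val}^-)$. It is PSPACE-hard to distinguish $\mathrm{val}^-=\lambda_1+1$ ("yes") from $\mathrm{val}^-\le\lambda_1-1$ ("no").

*Proof.* For each variable $x_i$ of $\varphi$, in order, create two adjacent vertices for the literals $x_i$ and $\bar x_i$.

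- If $x_i$ belongs to the player, both vertices have weight $m$.
- If $x_i$ is random, its positive vertex is risky and has weight $2m$, and its negative vertex has weight $m$. Identify $x_i$ with the bit of the risky vertex.

After these vertices, create for each clause a clique with one weight-1 vertex per literal. Join each such vertex to the variable vertex of the opposite literal.

Let $A$ be $m$ times the number of player variables plus $3m/2$ times the number of random variables. We claim that this game has value $A+\mathrm{val}(\varphi)$.

To attain this value, play $\varphi$ optimally. Pick the true literal of every variable and one true literal in every satisfied clause.

Conversely, a legal policy defines a way of playing $\varphi$: set a player variable to 1 exactly when its positive vertex is picked. Fix an outcome of the coins. On no variable can the policy earn more than the weight of the true literal. If it picks the true literal of every variable, its clause earnings are at most the number of satisfied clauses. Otherwise it loses at least $m$ on the variables and earns at most $m$ on the clauses. This proves the claim.

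Finally, prepend a non-risky vertex of weight $A+m-1$, adjacent to all others. ∎

## 3. The formula

Fix a selection game without isolated vertices. Define
$$W=3(N^2+3N),\qquad \Delta=3WN^3,\qquad M=8\Delta,\qquad s=M\Lambda,$$
$$D=16N^2Ws,\qquad L=ND,\qquad \eta=1/L.$$
Give the edges distinct labels $h_e\in\{1,\dots,|E|\}$. For each vertex put $h_v=N^2+3(N-v)+2$.

The formula has the form (1), and all costs are 1. We call $w_g$ the *guard* of term $g$ and the variables in $Y_g$ its *items*.

There is a *choice term* $T_v$, with guard $w_v$, for every vertex $v$. There is a *chance term* $U_k$, with guard $\xi_k$, for every $k\in R$. Each item $y$ has a *level* $\ell(y)$ and a *weight* $p_y\le W$:

| Term | Items | Number | Level | Weight |
|---|---|---|---|---|
| $T_v$ | heads | $L-D\deg v$ | $h_v$ | $h_v$ |
| $T_v$ | edge items, for each $e\ni v$ | $D$ | $h_e$ | $h_e$ |
| $U_k$ | head | $1$ | $h_k+1$ | $3(h_k+1)$ |
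| $U_k$ | signals | $s$ | $h_k-1$ | $h_k-1$ |

Let $C_g$ be the number of heads of term $g$. The term $T_v$ has exactly $L$ items, of which $C_v\ge D$ are heads. Edge items have lower levels than all other items. Two items in different terms have equal levels only if they belong to the same edge. The number $n$ of variables is polynomial in $N$ and $\Lambda$.

The probabilities are
$$\Pr[y=1]=\varepsilon p_y,\qquad \Pr[\xi_k=1]=\tfrac12,\qquad \Pr[w_v=0]=\eta(1+\varepsilon\theta_v).$$
The rationals $\theta_v$ are defined in (9) below and do not depend on $\varepsilon$. Given them, put
$$B=\big\lceil\max(W,|\theta_1|,\dots,|\theta_N|)\big\rceil,\qquad \varepsilon=\frac1{3n^3B^2}.$$
All probabilities then lie in $(0,1)$.

Write $\mathbb E_\varepsilon$ for expectation under this distribution. Write $\mathbb E_0$ for expectation under the *base distribution*, obtained by replacing $\varepsilon$ with 0. Under the base distribution every item is 0, and the guard of $g$ is 1 with probability $\pi_g\in\{1-\eta,\tfrac12\}$. A strategy must still determine $F$ logically, so the same strategies are valid for both distributions.

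Couple the two distributions variable by variable. This shows that, for every function $f$ of the input,
$$|\mathbb E_\varepsilon f-\mathbb E_0f|\le nB\varepsilon\,(\max f-\min f).\tag{2}$$

## 4. The cost to first order

A *state* $S$ is a partial assignment. Let $V_\varepsilon(S)$ be the optimal expected number of further tests. Let $Q_\varepsilon(S,x)$ be the same quantity when $x$ must be tested next. Define $V_0$ and $Q_0$ likewise, with the untested variables drawn from the base distribution. By (2),
$$|V_\varepsilon-V_0|\le\delta\quad\text{and}\quad|Q_\varepsilon-Q_0|\le\delta,\qquad\text{where }\delta=n^2B\varepsilon<\eta/2.\tag{3}$$

A state is *quiet* if every tested item is 0. If term $g$ has $r$ untested items in a quiet state $S$, put
$$\Phi_g(S)=\begin{cases}0&\text{if its guard is known to be }0,\\ r&\text{if its guard is known to be }1,\\ \min(r,\,1+\pi_gr)&\text{if its guard is untested.}\end{cases}$$

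**Lemma 4.** For quiet $S$ we have $V_0(S)=\sum_g\Phi_g(S)$. Let $S^+$ arise from $S$ by changing one tested item of $g$ to 1.

- If $w_g$ is known to be 1, then $V_0(S^+)=0$.
- If $w_g$ is untested, then $V_0(S^+)=1+(1-\pi_g)\sum_{g'\ne g}\Phi_{g'}(S)$.

*Proof.* Starting from $S$, every term must be certified false, either by a zero guard or by testing all its items. For a single term this has optimal cost $\Phi_g(S)$. Indeed, testing $j<r$ items and then the guard costs $j+1+\pi_g(r-j)\ge1+\pi_gr$.

Fixing the variables of all other terms turns any strategy into a procedure for $g$ alone, so these lower bounds add. Handling the terms one after another attains their sum.

In $S^+$, a guard known to be 1 determines $F$. An untested $w_g$ must be tested, because no other term is true under the base distribution. If it is 0, all other terms must be certified false. Testing $w_g$ first attains the resulting bound. ∎

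A term is *untouched* if none of its variables has been tested. In a quiet state, call the following tests *admissible*:

1. the guard of an untouched term;
2. an item whose guard is known to be 1;
3. an item of a choice term whose guard is untested.

A *schedule* is a deterministic adaptive rule that, as long as all items come out 0, makes admissible tests until none remains. At that point $F=0$ is certified. Let $\mathrm{cost}(\sigma)$ be the true expected cost of following a schedule $\sigma$ until it ends or finds an item equal to 1, and then continuing optimally.

**Lemma 5.** In a quiet state reached by admissible tests, every admissible test of term $g$ decreases $\Phi_g$ by exactly 1 in base expectation. Every optimal strategy follows a schedule while the state is quiet. Hence $\mathrm{OPT}=\min_\sigma\mathrm{cost}(\sigma)$.

*Proof.* A choice term with an untested guard has $\Phi_g=r$, because $r\le L$. If it is untouched, this also equals $1+\pi_gr$. An untouched chance term has $\Phi_g=1+(s+1)/2$. The first claim follows.

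There are three kinds of inadmissible test. Their excess $Q_0(S,x)-V_0(S)$ is:

- $1$, for an item whose guard is known to be 0;
- $1/2$, for an item of an untouched chance term;
- $1-\eta r\ge\eta$, for the guard of a choice term with $r<L$ untested items.

By (3), each has $Q_\varepsilon(S,x)>V_\varepsilon(S)$. Every node of a strategy is reached with positive probability, so an optimal strategy makes none of these tests. ∎

Assign a *reward* to each admissible test:

- Testing $w_v$ earns $\theta_v$.
- Testing $\xi_k$ earns 0.
- Testing an item $y$ earns $p_y\big(V_0(S')-V_0(S^+)\big)$, where $S'$ and $S^+$ are the states after the outcomes 0 and 1.

Let $\Gamma(\sigma)$ be the expected total reward under the base distribution, and let $\Phi_0=V_0(\emptyset)$.

**Lemma 6.** Every schedule satisfies $|\mathrm{cost}(\sigma)-\Phi_0+\varepsilon\Gamma(\sigma)|\le\varepsilon$.

*Proof.* Let $S_0,\dots,S_\tau$ be the states visited until the schedule ends or finds an item equal to 1. Then $\mathrm{cost}(\sigma)=\mathbb E_\varepsilon[\tau+V_\varepsilon(S_\tau)]$.

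Both $V_\varepsilon(S_\tau)$ and $V_0(S_\tau)$ vanish unless some item is 1. Replacing $V_\varepsilon$ with $V_0$ therefore changes the expectation by at most $nB\varepsilon\delta=n^3B^2\varepsilon^2$. Next,
$$\tau+V_0(S_\tau)=\Phi_0+\sum_{j<\tau}\big(1+V_0(S_{j+1})-V_0(S_j)\big).$$

By Lemma 5, each summand has conditional mean 0 under the base distribution. Under the true distribution its conditional mean is exactly $-\varepsilon$ times the reward. For an item this is the definition of the reward. For $w_v$, the outcome 0 gains probability $\varepsilon\eta\theta_v$ and saves $L$ tests.

The total reward lies in $[-Bn^2,Bn^2]$. By (2), its true expectation differs from $\Gamma(\sigma)$ by at most $2n^3B^2\varepsilon$. The total error is at most $3n^3B^2\varepsilon^2=\varepsilon$. ∎

## 5. The interchange argument

Fix a schedule. **From now on, all probabilities and expectations refer to the base distribution.**

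Put $d_g=1$ if the first test in term $g$ is an item, and $d_g=0$ if it is the guard. Chance terms always have $d_g=0$. Write $d_v$ for the value belonging to $T_v$. It is decided before $w_v$ can be read, so changing $w_v$ alone never changes $d_v$.

For an item $y$ of $g$ that is tested during the run, define
$$a_y=p_y(1-\eta d_g),\qquad b_y=\begin{cases}1+\dfrac{1-d_g}{\pi_gC_g}&\text{if $y$ is a head},\\[2mm]1&\text{otherwise.}\end{cases}$$
For an item that is never tested, put $a_y=b_y=0$. The number $b_y$ is the cost of $y$ together with its share of the guard's cost.

For a tested chance item, $a_y/b_y=\ell(y)$. For a tested choice item, $a_y/b_y$ lies between $\ell(y)(1-2/D)$ and $\ell(y)$, and the lower bound is at least $\ell(y)-\frac12$. Levels are integers, so for tested items
$$\ell(y)>\ell(y')\quad\Longrightarrow\quad a_yb_{y'}-a_{y'}b_y\ge\tfrac12.\tag{4}$$

Write $x\prec x'$ if both variables are tested and $x$ is tested first. Let $g(y)$ be the term of $y$. Let $\chi_g$ indicate that the items of $g$ are tested; a schedule tests all of them or none. Define
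$$\Psi=\sum_{\substack{\{y,y'\}\\ g(y)\ne g(y')}}\max(a_yb_{y'},\,a_{y'}b_y)+\sum_g\Big(\chi_g\sum_{\{y,y'\}\subseteq Y_g}\max(p_y,p_{y'})-d_g\sum_{y\in Y_g}p_y\Big),$$
where $\{y,y'\}$ ranges over unordered pairs of distinct items. With $z^+=\max(z,0)$, define
$$\mathrm{Loss}=\sum_{\substack{y\prec y'\\ g(y)\ne g(y')}}(a_{y'}b_y-a_yb_{y'})^+ +\sum_{\substack{w_{g(y')}\prec y\prec y'\\ g(y)\ne g(y')}}a_y(b_{y'}-1)+\sum_{\substack{y\prec y'\\ g(y)=g(y')}}(p_{y'}-p_y)^+.$$

All summands of Loss are nonnegative. The first and third sums measure inversions of the greedy order. The second measures guards that are tested too early.

**Lemma 7.** $\ \Gamma(\sigma)=\mathbb E\big[\Psi+\sum_v\theta_v(1-d_v)-\mathrm{Loss}\big]$.

*Proof.* The guards earn $\sum_v\theta_v(1-d_v)$. By Lemma 4, a tested item $y$ of $g$ earns
$$a_y\sum_{g'\ne g}\Phi_{g'}(S')+p_y(r_y-d_g).\tag{5}$$
Here $S'$ is the state just after $y$, and $r_y$ is the number of items of $g$ tested later.

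We have $\sum_yp_yr_y=\sum_{y\prec y',\,g(y)=g(y')}p_y$. So the second parts of (5) add up to the second sum of $\Psi$ minus the third sum of Loss.

By Lemma 5, $\Phi_{g'}(S')$ is the conditional expected number of later tests in $g'$. Whether a guard is tested does not depend on its own value. We may therefore count a later test of $w_{g'}$ as $w_{g'}/\pi_{g'}$ without changing this expectation. On every run,
$$\mathbf 1[y\prec w_{g'}]\,\frac{w_{g'}}{\pi_{g'}}=\sum_{\substack{y'\in Y_{g'}\\ y\prec y'}}(b_{y'}-1)-\sum_{\substack{y'\in Y_{g'}\\ w_{g'}\prec y\prec y'}}(b_{y'}-1).$$
Indeed, if $y\prec w_{g'}$ and $w_{g'}=1$, then all $C_{g'}$ heads follow $y$, and both sides equal $1/\pi_{g'}$. In every other case both sides are 0.

The number $a_y$ is known at state $S'$. Hence the first parts of (5) have the same total expectation as
$$\sum_{\substack{y\prec y'\\ g(y)\ne g(y')}}a_yb_{y'}\ -\ (\text{second sum of Loss}).$$
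The displayed sum equals the first sum of $\Psi$ minus the first sum of Loss. ∎

Call a vertex $v$ *spoiled* if some $\xi_k$ with $k>v$ is tested while $T_v$ is untouched. Let Peek be the event that some vertex is spoiled.

**Lemma 8.** $\ \mathbb E[\mathrm{Loss}]\ge\frac D8\Pr[\mathrm{Peek}]$.

*Proof.* Condition on a history at which the schedule is about to spoil a vertex for the first time. Say it is about to test $\xi_k$ while $T_v$ is untouched, with $v<k$. Neither $\xi_k$ nor $w_v$ has been read, so both equal 1 with probability $(1-\eta)/2\ge1/4$.

In that event, the head $x$ of $U_k$ and all heads of $T_v$ are tested after $\xi_k$. Consider any head $y$ of $T_v$.

- If $y\prec x$, the second sum of Loss contains $a_y(b_x-1)=2a_y\ge\frac12$.
- If $x\prec y$, the first sum contains a summand of at least $\frac12$, by (4) and $h_v>h_k+1$.

There are at least $D$ such heads, so $\mathrm{Loss}\ge D/2$ in that event. ∎

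## 6. The reward of the greedy order

Call an expression *affine* if it has the form $\gamma_0+\sum_v\gamma_v\,\mathbb E d_v$ with coefficients that depend only on the game. In particular, the coefficients do not depend on the schedule, on $\theta$, or on $\varepsilon$. We write $\pm\Delta$ for an error of absolute value at most $\Delta$.

**Lemma 9.** There are polynomial-time computable coefficients, depending only on the game, such that every schedule satisfies
$$\mathbb E\Psi=\gamma_0+\sum_v\gamma_v\,\mathbb Ed_v+\sum_{k\in R}\sum_{v\le k}c_{kv}\,\mathbb E[\xi_kd_v]-\sum_{uv\in E}\kappa_{uv}\,\mathbb E[d_ud_v]\ \pm\Delta.$$
They satisfy $0\le c_{kv}\le2Ws$, $\ c_{kk}\ge s$, and $\kappa_{uv}\ge s$.

*Proof.* The second sum of $\Psi$ has affine expectation. Indeed, $\mathbb E\chi_g$ is $1/2$ for a chance term and $1-\eta+\eta\,\mathbb Ed_v$ for $T_v$.

Let $y$ be an item of $T_v$. Put $\beta_y=1/C_v$ if $y$ is a head, and $\beta_y=0$ otherwise. Then
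$$a_y=p_y\big((1-d_v)w_v+d_v(1-\eta)\big),\qquad b_y=(1-d_v)w_v\Big(1+\frac{\beta_y}{1-\eta}\Big)+d_v.$$
Average over $w_v$ with all other guards fixed. Since $d_v$ does not depend on $w_v$, the averages are
$$\bar a_y=p_y(1-\eta),\qquad \bar b_y=1-(1-d_v)(\eta-\beta_y).\tag{6}$$
Consequently,
$$\sum_{y\in T_v}\bar b_y=L,\qquad \sum_{\text{edge items }y\in T_v}\bar b_y=(1-\eta)D\deg v+\frac{\deg v}{N}\,d_v.\tag{7}$$
We also have the pointwise bounds
$$|a_y-\bar a_y|\le W(1-w_v+\eta),\qquad |b_y-1|\le1-w_v+2/D.\tag{8}$$

Now take items $y,y'$ in different terms, with $\ell(y)\ge\ell(y')$. If their levels differ, their contribution to $\Psi$ is $a_yb_{y'}$. This follows from (4) when both are tested, and otherwise both products are 0. Cases 1–4 treat different levels.

*Case 1: both are chance items.* The contribution is a constant times a product of two independent fair bits. Its expectation is constant.

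*Case 2: $y\in T_v$ and $y'\in U_k$.* Here $b_{y'}$ depends only on $\xi_k$. By (6), the expectation is the constant $\bar a_y\,\mathbb Eb_{y'}$.

*Case 3: $y\in U_k$ and $y'\in T_v$.* The expectation is $p_y\,\mathbb E[\xi_k\bar b_{y'}]$. Fix $y$ and sum over all $y'\in T_v$ of lower level.

If $\ell(y)>h_v$, these are all the items of $T_v$, and the sum is constant by (7). If $\ell(y)<h_v$, they are the edge items. By (7), the sum is then a constant plus $p_y\frac{\deg v}{N}\,\mathbb E[\xi_kd_v]$. This gives the coefficient
$$c_{kv}=\frac{\deg v}{N}\sum_{y\in U_k:\ \ell(y)<h_v}p_y.$$
It vanishes for $v>k$ and is at most $(s+1)W\le2Ws$. Moreover, $c_{kk}=s(h_k-1)\deg(k)/N\ge s$.

*Case 4: $y\in T_u$ and $y'\in T_v$.* Since $\mathbb Ea_y=\bar a_y$,
$$\mathbb E[a_yb_{y'}]=\bar a_y\,\mathbb E\bar b_{y'}+\mathbb E\big[(a_y-\bar a_y)(b_{y'}-1)\big].$$
The first term is affine. By (8) and the independence of $w_u$ and $w_v$, the second has absolute value at most $W\cdot2\eta\cdot(\eta+2/D)\le6W\eta/D$.

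*Case 5: equal levels.* The items belong to one edge $e=uv$, and $b_y,b_{y'}\in\{0,1\}$. Their contribution is
$$h_e\,b_yb_{y'}(1-\eta d_ud_v)=h_e\big(b_y+b_{y'}-1+(1-b_y)(1-b_{y'})-\eta d_ud_v\big).$$
Here we used that $d_ud_v=1$ implies $b_yb_{y'}=1$. The product $(1-b_y)(1-b_{y'})$ is nonzero only if $w_u=w_v=0$. So the expectation is an affine expression minus $h_e\eta\,\mathbb E[d_ud_v]$, with error at most $W\eta^2\le 6W\eta/D$. Each edge has $D^2$ such pairs, which gives $\kappa_{uv}=h_eD/N\ge s$.

Cases 4 and 5 cover at most $(NL)^2/2$ pairs. The total error is therefore at most $\frac12(NL)^2\cdot6W\eta/D=3WN^3=\Delta$. All coefficients are obtained by adding the explicit expressions above. ∎

We can now finish the construction. Put $\kappa_v=c_{vv}$ for $v\in R$ and $\kappa_v=0$ otherwise. Define
$$\theta_v=\gamma_v+\kappa_v+\frac12\sum_{k\in R,\ k>v}c_{kv}-M\lambda_v,\qquad \Gamma_0=\gamma_0+\sum_v\theta_v.\tag{9}$$

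The expressions in the proof show that $\theta_v$ is an integer multiple of $1/(2L^2C_v)$ and that $|\theta_v|\le n^{O(1)}$. Thus $1/\varepsilon$ and the denominators of all probabilities are at most $n^{O(1)}$.

Lemmas 7 and 9 now give
$$\Gamma(\sigma)=\Gamma_0+\mathbb E\big[H(d)+J(d)-\mathrm{Loss}\big]\pm\Delta,\tag{10}$$
where
$$H(d)=M\sum_v\lambda_vd_v-\sum_{v\in R}\kappa_v(1-\xi_v)d_v-\sum_{uv\in E}\kappa_{uv}d_ud_v,$$
$$J(d)=\sum_{k\in R}\sum_{v<k}c_{kv}\big(\xi_k-\tfrac12\big)d_v.$$

The function $H$ is $M$ times the payoff of the game, with a penalty of at least $s=M\Lambda$ for each violation of legality. Also $\mathbb EJ(d)=0$ whenever $d$ is a policy, because $d_v$ is then independent of $\xi_k$ for $k>v$.

## 7. Schedules and policies

**Lemma 10.** Some schedule has $\Gamma(\sigma)\ge\Gamma_0+M\,\mathrm{val}-\Delta$.

*Proof.* Let $d$ be an optimal legal policy. The schedule below skips all items whose guard has been found to be 0. For $v=1,\dots,N$:

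1. If $v\in R$, test $\xi_v$ and then the head of $U_v$.
2. Compute $d_v$ from the bits seen so far. If $d_v=0$, test $w_v$.
3. Test the heads of $T_v$.
4. If $v\in R$, test the signals of $U_v$.

Finally, test the edge items in nonincreasing order of $a_y$.

All these tests are admissible. Items are tested in nonincreasing order of $a_y/b_y$, and within each term in nonincreasing order of $p_y$. No item of another term comes between a guard and its heads. Hence $\mathrm{Loss}=0$. Since $\mathbb EH(d)=M\,\mathrm{val}$ and $\mathbb EJ(d)=0$, the claim follows from (10). ∎

For the converse, take any schedule. Put $d'_v=0$ if $v$ is spoiled, and $d'_v=d_v$ otherwise.

For each fixed value of $w=(w_1,\dots,w_N)$, the vector $d'$ is a policy. To compute $d'_v$, simulate the schedule until it either touches $T_v$ or asks for some $\xi_k$ with $k>v$. This uses only $\xi_1,\dots,\xi_v$. It follows that
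$$\hat d_v=d'_v\,\xi_v\prod_{u<v,\ uv\in E}(1-d'_u)$$
is a legal policy for each fixed $w$. Since $w$ is independent of $\xi$,
$$\mathrm{earn}(\sigma):=\mathbb E\sum_v\lambda_v\hat d_v\le\mathrm{val}.$$

**Lemma 11.** Every schedule has $\Gamma(\sigma)\le\Gamma_0+M\big(\mathrm{earn}(\sigma)-\Pr[\mathrm{Peek}]\big)+\Delta$.

*Proof.* We have $d'=d$ outside Peek, and $d'\le d$ always. Therefore $H(d)-H(d')\le s$ and $|J(d)-J(d')|\le N^2Ws/2$. This gives
$$H(d)+J(d)\le H(d')+J(d')+N^2Ws\cdot\mathbf 1[\mathrm{Peek}].$$

Conditioning on $w$ shows that $\mathbb EJ(d')=0$. On every run we also have $H(d')\le M\sum_v\lambda_v\hat d_v$. This is clear if $d'=\hat d$. Otherwise $d'$ pays a penalty, and $H(d')\le0$.

Lemma 8 gives $\mathbb E[\mathrm{Loss}]\ge2N^2Ws\Pr[\mathrm{Peek}]$. Substitute these bounds in (10) and use $N^2Ws\ge M$. ∎

Lemmas 5, 6, 10 and 11 together prove
$$\boxed{\ \big|\mathrm{OPT}-(\Phi_0-\varepsilon\Gamma_0-\varepsilon M\,\mathrm{val})\big|\le\varepsilon(\Delta+1)\le\varepsilon M/4.\ }\tag{11}$$

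## 8. Proof of Theorem 1

**Membership in PSPACE.** This is standard; see also [15]. Evaluate the recursion for the optimal remaining cost depth-first over partial assignments. The recursion has depth at most $n$. Every value is at most the total cost, and its denominator divides the product of the input denominators. Polynomial space therefore suffices.

**Parts (a) and (b).** Apply the construction to a game from Lemma 3. This takes polynomial time. Put
$$t=\Phi_0-\varepsilon\Gamma_0-\varepsilon M\big(\lambda_1+\tfrac12\big).$$
In a yes-instance $\mathrm{val}=\lambda_1+1$, so (11) gives $\mathrm{OPT}\le t-\varepsilon M/4$. In a no-instance $\mathrm{val}=\lambda_1$, so $\mathrm{OPT}\ge t+\varepsilon M/4$.

We showed after (9) that $1/\varepsilon$ and the denominators of the probabilities are polynomially bounded. This proves the stated hardness. Since $\mathrm{OPT}\le n$, an FPTAS would distinguish the two cases.

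**Part (c).** Use the same instance, and suppose an oracle returns an optimal first test. Query it repeatedly on the residual instance, answering 0 for items and 1 for choice guards. Stop when it names a variable of $T_1$ or of a chance term. Each residual instance is read-once, with unit costs and depth at most three.

The tests named by the oracle form the beginning of a branch of some optimal strategy. Let $\sigma$ be the schedule of that strategy, given by Lemma 5. A schedule touches every term, so the procedure stops within $n$ queries.

By Lemma 6, $\Gamma(\sigma)$ is within 2 of the maximum of $\Gamma$. Lemmas 10 and 11 then give
$$\mathrm{earn}(\sigma)-\Pr[\mathrm{Peek}]\ \ge\ \mathrm{val}-\frac{2\Delta+2}{M}\ \ge\ \mathrm{val}-\tfrac12.\tag{12}$$

Let $\mathcal A$ be the event that all choice guards equal 1. Then $\Pr[\mathcal A]\ge1-N\eta>\frac12$. On $\mathcal A$, the run of $\sigma$ begins with the branch we simulated.

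Suppose the oracle stops at a chance term. By admissibility it names the guard $\xi_k$, and $k>1$ because $1\notin R$. Vertex 1 is then spoiled on $\mathcal A$. This contradicts (12), since $\mathrm{earn}(\sigma)\le\mathrm{val}$.

So the oracle names a variable of $T_1$. There are two possibilities.

- It names an item. Then $\hat d_1=1$ on $\mathcal A$, and the conditional earning is $\lambda_1$. In a yes-instance this equals $\mathrm{val}-1$.
- It names $w_1$. Then $\hat d_1=0$ on $\mathcal A$, and the conditional earning is at most $\mathrm{val}^-$. In a no-instance this is at most $\mathrm{val}-1$.

For every other value of $w$, the conditional earning is at most $\mathrm{val}$. A conditional earning of at most $\mathrm{val}-1$ on $\mathcal A$ would thus give $\mathrm{earn}(\sigma)<\mathrm{val}-\frac12$, contradicting (12). Hence the oracle names $w_1$ if and only if the game is a yes-instance. ∎

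## 9. Remarks

With $R=\emptyset$ and unit weights, $\mathrm{val}$ is the independence number of the graph. So (11) proves strong NP-hardness without using Theorem 2.

By Boolean duality, Theorem 1 also holds with AND and OR exchanged.

The construction uses non-uniform probabilities and gives an inverse-polynomial gap. It does not settle the case in which every probability is $1/2$, or whether a constant-factor approximation exists.

## References

1. S. R. Allen, L. Hellerstein, D. Kletenik, T. Ünlüyurt. Evaluation of monotone DNF formulas. *Algorithmica* 77, 2017.
2. E. Boros, T. Ünlüyurt. Sequential testing of series-parallel systems of small depth. In *Computing Tools for Modeling, Optimization and Simulation*, 2000.
3. A. Condon, J. Feigenbaum, C. Lund, P. Shor. Random debaters and the hardness of approximating stochastic functions. *SIAM J. Comput.* 26(2):369–400, 1997.
4. A. Deshpande, L. Hellerstein, D. Kletenik. Approximation algorithms for stochastic Boolean function evaluation and stochastic submodular set cover. arXiv:1303.0726.
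5. F. Duman Keles, L. Hellerstein, K. Marwaha, C. Musco, X. Yang. An exact algorithm for the Unanimous Vote problem. SOSA 2026; arXiv:2510.16678.
6. R. Greiner, R. Hayward, M. Jankowska, M. Molloy. Finding optimal satisficing strategies for and-or trees. *Artificial Intelligence* 170, 2006.
7. F. Happach, L. Hellerstein, T. Lidbetter. A general framework for approximating min sum ordering problems. arXiv:2004.05954.
8. L. Hellerstein, D. Kletenik, N. Liu, R. T. Witter. Adaptivity gaps for the stochastic Boolean function evaluation problem. arXiv:2208.03810.
9. L. Hellerstein, B. M. Plank, K. Schewior. Approximating matroid basis testing for partition matroids using budget-in-expectation. arXiv:2601.06723.
10. R. Kleinberg, B. Waggoner, E. G. Weyl. Descending price optimally coordinates search. EC 2016.
11. C. Papadimitriou, T. Pollner, A. Saberi, D. Wajc. Online stochastic max-weight bipartite matching: beyond prophet inequalities. arXiv:2102.10261.
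12. W. E. Smith. Various optimizers for single-stage production. *Naval Research Logistics Quarterly* 3, 1956.
13. M. Tarsi. Optimal search on some game trees. *J. ACM* 30, 1983.
14. R. Weber. On the Gittins index for multiarmed bandits. *Ann. Appl. Probab.* 2, 1992.
15. X. Zong, T. Lehtonen, J. Rintanen. Cost-optimal decision diagrams for stochastic Boolean function evaluation. arXiv:2606.24672.
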